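\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\proof}{\noindent{\it Proof. }}
\newcommand{\proofend}{\hfill $\Box$\medskip}
\newcommand{\rem}{\noindent{\it Remark. }}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\Ql}{\bar{\mathbb Q}_l}
\newcommand{\E}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\id}{\operatorname{id}}
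\newcommand{\add}{\operatorname{add}}
\newcommand{\ar}{{\rm ar}}
\newcommand{\eh}{{\rm eh}}
\newcommand{\et}{{\rm et}}

\title{Arithmetic cohomology over finite fields\\ and the density of algebraic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Geisser deduced the finite generation of arithmetic cohomology, and a formula
for special values of $\zeta$-functions, from resolution of singularities and
the conjectures of Tate and Beilinson. We replace the two conjectures by one
inequality, which is also necessary: on high powers of smooth projective
varieties, algebraic cycles should account for a proportion greater than one half
of the poles of the $\zeta$-function. Any positive proportion implies that Chow motives over
finite fields are finite dimensional. The proof uses the Langlands correspondence
for the projective line.
\end{abstract}

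\section{Introduction}
In \cite{G}, Geisser extended Lichtenbaum's Weil-etale cohomology
$H^i_W(X,\Z(n))$ of smooth projective varieties to a theory $H^i_c(X_\ar,\Z(n))$
for separated schemes $X$ of finite type over a finite field $\F_q$ of
characteristic $p$. He predicted the following for all $X$ and all $n\in\Z$.

\begin{conjecture}\label{conj}
a) For $l\ne p$, the map
$H^i_c(X_\eh,\Z(n))\otimes\Q_l\to H^i_c(\bar X_\et,\Q_l(n))^{{\rm Gal}(\bar\F_q/\F_q)}$
is bijective, and $H^i_c(\bar X_\et,\Q_l(n))$ is semi-simple at the eigenvalue $1$.

b) The groups $H^i_c(X_\ar,\Z(n))$ are finitely generated and almost all zero,
and $H^i_c(X_\ar,\Z(n))\otimes\Z_l\cong H^i_c(X_\et,\Z_l(n))$ for $l\ne p$.

c) The integer $\rho_n=\sum_i(-1)^i\,i\cdot\rk H^i_c(X_\ar,\Z(n))$ equals
$\ord_{s=n}\zeta(X,s)$, and as $s\to n$,
$$\zeta(X,s)\sim\pm(1-q^{n-s})^{\rho_n}\cdot\chi(H^*_c(X_\ar,\Z(n)),e)\cdot q^{\chi(n)}.$$
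\end{conjecture}

The Euler characteristic is formed with respect to cup product with a generator
$e$ of $H^1_W(\F_q,\Z)$, and $\chi(n)$ is the eh-version of Milne's correcting
term. Write $R(d)$ for resolution of singularities up to dimension $d$, in the
sense of \cite[\S2]{G}. By \cite[Thm. 1.5]{G}, the conjecture is true for curves,
and under resolution for $n\le0$. The general case is derived there from
resolution and two conjectures on smooth projective varieties $Y$. Tate's
conjecture says that the rank of the group $A^n_{num}(Y)$ of cycles modulo numerical
equivalence is the order of the pole of $\zeta(Y,s)$ at $s=n$. Beilinson's
conjecture says that $CH^n(Y)\otimes\Q=A^n_{num}(Y)\otimes\Q$.

We show that no assumption on rational equivalence is needed, and that a rough
lower bound for the number of cycles is enough. For non-empty $Y$ put
$$a(Y)=\sum_n\rk A^n_{num}(Y),\qquad b(Y)=-\sum_n\ord_{s=n}\zeta(Y,s).$$
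We have $a(Y)\le b(Y)$ term by term, and Tate's conjecture asserts equality.

\begin{theorem}\label{density}
Let $Y$ be smooth and projective over $\F_q$. There are an integer $g\ge0$ and a
constant $c>0$ such that $a(Y^{2j})/b(Y^{2j})\sim c\,j^{-g/2}$ as $j\to\infty$.
The limit $\delta(Y)$ of this ratio is $0$ or the reciprocal of an integer.

a) If $\delta(Y)>0$, then $l$-adic homological and numerical equivalence agree on
all powers of $Y$.

b) If $\delta(Y)>\frac12$, then all powers of $Y$ satisfy Tate's conjecture.
\end{theorem}

We call $\delta(Y)$ the density of algebraic cycles. Our main result is the following.

\begin{theorem}\label{main}
Assume $R(d)$, and let $X$ be separated of finite type over $\F_q$, of dimension at
most $d$.

a) If $\delta(Y)>\frac12$ for all smooth projective $Y/\F_q$, then Conjecture
\ref{conj} holds for $X$ and every $n$.

b) If $\delta(Y)>0$ for all smooth projective $Y/\F_q$, then Conjecture \ref{conj}
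holds for $X$ and every $n\ge d$. If moreover $X$ is smooth and projective, then
it holds for a given $n$ if and only if $X$ satisfies Tate's conjecture in
codimension $n$.
\end{theorem}

For the groups $H^i_W(X,\Z(n))$ of smooth projective varieties, $R(d)$ is not
needed. Their finite generation implies Tate's conjecture \cite[Thm. 1.2]{GW}, so
the hypothesis in a) is necessary. It is satisfied if
$a(Y)\ge c\cdot b(Y)$ for all $Y$ with a constant $c>\frac12$. The
hypothesis in b) is satisfied as soon as $\sqrt j\cdot a(Y^{2j})/b(Y^{2j})$ is
unbounded for each $Y$, and we do not know whether it implies Tate's conjecture. The link between
the two theorems is

\begin{theorem}\label{kimura}
If $l$-adic homological and numerical equivalence agree for all smooth projective
varieties over $\bar\F_p$, for one prime $l\ne p$, then the Chow motive of every
smooth projective variety over $\F_q$ is finite dimensional in the sense of Kimura
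and O'Sullivan.
\end{theorem}

Theorem \ref{main} is conditional: we prove neither the inequalities nor
resolution of singularities.

Kahn \cite{Kahn}, building on Soul\'e \cite{Soule} and Geisser \cite{GT}, showed
that finite dimensionality and Tate's conjecture imply Beilinson's conjecture and the
finite generation of Weil-etale cohomology. This covers varieties of abelian type,
for which Tate's conjecture has recently been obtained \cite{OpenAI,Abelian}.
Balkan and Schreieder \cite{BS} reformulated the conjectures of Tate and Beilinson
in terms of birational invariants. Elmanto and Morrow \cite{EM} compared etale and
eh-cohomology of smooth schemes without resolution, and Hyslop \cite{Hyslop} gave
$l$-adic and $p$-adic formulas for special values without semi-simplicity. Proofs of
resolution (see \cite[App. B]{Park}) and of the conjectures of Tate and Beilinson
\cite{Sun} have been announced. We do not use them.

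For Theorem \ref{kimura} we fiber a variety over $\PP^1$, and have to show that a
high symmetric power of the cohomology of a motivic local system vanishes. In rank
one, Deligne's proof of the $l$-adic statement descends symmetric powers to a
generalized Jacobian. In higher rank we use the stack of vector bundles, following
Drinfeld, Laumon \cite{Laumon} and Frenkel, Gaitsgory and Vilonen \cite{FGV}. Hecke
correspondences give a map to a motive whose cohomology vanishes for an elementary
reason. Lafforgue's theorem shows that this map is injective on $l$-adic
realizations, and the hypothesis allows us to split it.

\smallskip
\noindent{\it Notation.} We fix $l\ne p$ and an isomorphism $\Ql\cong\mathbb C$, which is
also used to define Frobenius weights. Until Section \ref{arith}, motives and Chow
groups have coefficients in $\Lambda=\bar\Q$. The letter $k$ denotes an
algebraically closed field of finite transcendence degree over $\F_p$, and (D)
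denotes the hypothesis of Theorem \ref{kimura}.

\section{The density of algebraic cycles}
{\it Proof of Theorem \ref{density}.}
Numerical motives over $\F_q$ form a semi-simple Tannakian category, after the usual
change of signs \cite{Jannsen,KM}. Hence the tensor subcategory generated by $h(Y)$
and the Lefschetz motive $\LL$ is the category of representations of a reductive,
possibly disconnected, group $G$. Let $V$ be the representation given by $h(Y)$.
The Frobenius is a central element of $G$; let $P$ be the Zariski closure of the
group it generates. Since traces are intersection numbers, it has the same
eigenvalues on $V$ as on $H^*(\bar Y,\Q_l)$. Let $G_1\supseteq P_1$ be the kernels
of the character $\LL$ on $G$ and $P$. This character is surjective on $P$, so that
$G/P=G_1/P_1$ and
$$a(Y^j)=\dim(V^{\otimes j})^{G_1},\qquad b(Y^j)=\dim(V^{\otimes j})^{P_1}.$$

Choose maximal compact subgroups $K\supseteq T$ of $G_1(\mathbb C)$ and
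$P_1(\mathbb C)$, and let $\psi$ be the character of $V$. The representation $V$ of
$K$ is faithful and self-dual, and contains the trivial representation. Therefore
$\psi$ is real, and $|\psi|$ attains its maximum $v=\dim V$ only at the identity,
where its Hessian is negative definite. Laplace's method gives
$$a(Y^{2j})=\int_K\psi^{2j}\sim c_K\,v^{2j}j^{-\dim K/2},\qquad
b(Y^{2j})=\int_T\psi^{2j}\sim c_T\,v^{2j}j^{-\dim T/2}.$$
This is the asymptotic formula, with $g=\dim G/P$. If $g=0$, then $T$ is open in
$K$, and comparison of the Haar measures gives $c_K/c_T=1/[G:P]$. If this exceeds
$\frac12$, then $G=P$, and b) follows.

For a), let $z\in CH^n(Y^j)$ be numerically trivial. We regard $z$ as a map
${\bf 1}\to M$, where $M$ is the summand of the homological motive $h^{2n}(Y^j)(n)$
on which the Frobenius is unipotent. The numerical motive of $M$ is a representation
of the finite group $G/P$. So there are invariant forms
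$f_i:{\rm Sym}^{d_i}M\to{\bf 1}$ of positive degrees whose only common zero is the
origin. For large $N$, contraction with the $f_i$,
$${\rm Sym}^NM\longrightarrow\textstyle\bigoplus_i{\rm Sym}^{N-d_i}M,$$
is then split injective modulo numerical equivalence. Represent the $f_i$ by cycles.
The map is injective on cohomology, because a numerically trivial endomorphism of
${\rm Sym}^NM$ has powers of trace zero, hence is nilpotent. It sends $z^N$ to
$(f_i(z^{d_i})z^{N-d_i})_i$, and the intersection numbers $f_i(z^{d_i})$ vanish. Thus
$z^N$, and hence $z$, is homologically trivial.
\proofend

\section{Preliminaries on motives}
Chow motives are contravariant. For an integer $d$ let
$$e_n=e^d_n=\frac1{n!}\sum_{\sigma\in S_n}{\rm sgn}(\sigma)^{d+1}\sigma.$$
A morphism $f$ is {\it $d$-finite} if $e_n^df^{\otimes n}=0$ for large $n$, and a
motive is $d$-finite if its identity is. This depends only on the parity of $d$, and
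we also say {\it even} or {\it odd}. A motive is finite dimensional if it is the sum
of an even and an odd motive. We use the following results of Kimura \cite{Kimura}.
The $d$-finite morphisms form an ideal. A morphism which is both even and odd is
$\otimes$-nilpotent, and a $\otimes$-nilpotent endomorphism is nilpotent. Finite
dimensionality is stable under sums, summands and tensor products. A homologically
trivial endomorphism of a finite dimensional motive is nilpotent. Tate motives are even,
and $h^1$ of a curve is odd.

\begin{lemma}\label{formal}
a) If $\id_M$ is the sum of an even and an odd morphism, then $M$ is finite dimensional.

b) Let $\gamma$ be $d$-finite. If some $\alpha^{\otimes j}$ is a sum of morphisms
$(1\otimes\dots\otimes\gamma\otimes\dots\otimes1)\circ c$, then $\alpha$ is $d$-finite.

c) Let $\alpha:M\to M'$ be $d$-finite. If
$e_n=c\circ(\alpha\otimes1^{\otimes n-1})\circ e_n$ on $M^{\otimes n}$ for some $n$ and $c$,
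then $M$ is $d$-finite.
\end{lemma}

\proof
a) Let $f$ be even and $1-f$ odd. Then $f(1-f)$ is nilpotent. Hence $\Lambda[f]$
contains an idempotent $\pi$ such that $f$ divides $\pi$ and $1-f$ divides $1-\pi$.

b) Every term of $\alpha^{\otimes jN}$ ends with $\gamma$ in $N$ positions, and
$e_{jN}$ absorbs the idempotent $e_N$ acting in these positions.

c) By induction on $j$, the idempotent $e_N$ factors through
$(\alpha^{\otimes j}\otimes1^{\otimes N-j})\circ e_N$ for $j\le N-n+1$: at each step
apply the hypothesis to $n$ of the unused factors. This morphism vanishes for large $j$.
\proofend

By \cite{Jannsen}, homological motives form a semi-simple abelian category if
homological and numerical equivalence agree. The next argument is modeled on Andr\'e's
deformation principle \cite{Andre}.

\begin{lemma}\label{Dk}
Under {\rm (D)}, homological and numerical equivalence agree over every subfield of $k$.
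\end{lemma}

\proof
We can work over $k$. Let $z$ be a cycle with non-zero class. Extend it to a smooth
projective family $\mathcal X\to S$, with $S$ smooth and connected over $\bar\F_p$, and
choose a closed point $s$. By \cite{dJ} there is an alteration
$\phi:\mathcal X'\to\mathcal X$ with $\mathcal X'$ open in a smooth projective $W$. The map
$$\rho:H^*(W)\to H^*(\mathcal X')\stackrel{\phi_*}{\to}H^*(\mathcal X)\to H^*(\mathcal X_s)$$
is induced by a correspondence. Its image is the space $I$ of monodromy invariants, by
degeneration of the Leray spectral sequence and weights, and the cup product pairing is
perfect on $I$ because the monodromy is semi-simple \cite{Deligne}. By (D), $I$ is a
self-dual homological motive, and $\rho$ has an algebraic section over $I$. The
non-zero cycle $z_s$ lies in $I$ and spans a direct summand. Hence there is a cycle $w$
on $W$ with $z_s\cdot\rho(w)\neq0$. The cycle $\phi_*(w|_{\mathcal X'})$ has non-zero
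intersection number with $z$ on the generic fiber.
\proofend

Let $DM(S)$ be the category of constructible motives over $S$. It has the six
operations, and an $l$-adic realization which commutes with them; a morphism is
invertible if it is so at all geometric points \cite{CD,CDet}. For $Y$ smooth and
projective, $\Hom(R\Gamma_c(W),R\Gamma(Y))=CH_{\dim Y}(W\times Y)$.

We also need the weight structure on $DM(S)$ \cite{Bondarko,Hebert}. If $f$ is proper with
regular source, then $f_*\Lambda$ has weight $0$. Over a field, the objects of weight $0$
are the Chow motives over the perfect closure. Weights $\le0$ are preserved by $f^*$,
$f_!$, $\otimes$, and by $f^!$ for smooth $f$. Weights $\ge0$ are preserved by $f^!$,
and $\Hom(K',K[1])=0$ if $K'$ has weights $\le0$ and $K$ has weights $\ge0$. For such
$K'$ and $K$, continuity and localization show that
\begin{equation}\label{extend}
\Hom(K',K)\to\Hom(K'_\eta,K_\eta)\quad\text{is surjective}
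\end{equation}
if $S$ is integral with generic point $\eta$.

\section{Hecke correspondences}
The results of this section are unconditional. Let $U\subseteq\A^1_k$ be an open set
containing $0$, and let $N$ be an effective divisor with support $\PP^1-U$. Let $\Bun$
be the stack of vector bundles of rank $r$ on $\PP^1$ with a trivialization over $N$.
Let $\mathfrak H^n$ be the stack of maps $g:\E'\to\E$ which respect the trivializations,
where $\deg\E-\deg\E'=n$. Such a map is injective. We have a smooth morphism and a
projective morphism
$$\sigma:\mathfrak H^n\to\Bun,\quad g\mapsto\E';\qquad
\pi:\mathfrak H^n\to\Bun\times U^{(n)},\quad g\mapsto(\E,{\rm div}\det g),$$
because their fibers are open subschemes of Quot-schemes defined by the condition that the
quotient is supported in $U$. For a lisse sheaf $E$ on $U$, let $E^{(n)}$ be the sheaf of
$S_n$-invariants in the direct image of $E^{\boxtimes n}$ on $U^{(n)}$.

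Fix $m>1$ prime to $p$ and a non-trivial character $\chi$ of $\mu_m$. Let $\cL$ be the
corresponding Kummer motive on $\mathbb G_m$, extended by zero to $\A^1$. Let $\cL_n$ be
its pull-back to $U^{(n)}$ along $t_1\cdots t_n$. The following is a geometric form of the
fact that a ramified twist of a Godement--Jacquet $L$-function is a polynomial.

\begin{lemma}\label{acyclic}
Let $\E',\E$ be geometric points of $\Bun$ with $n=\deg\E-\deg\E'\ge r\deg N$, and let $H$
be the affine space of maps $\E'\to\E$ respecting the trivializations. Then
$R\Gamma_c(H,\cL_n)=0$.
\end{lemma}

\proof
Write $\E'=\bigoplus\cO(a_j)$ and $\E=\bigoplus\cO(b_i)$ with non-increasing sequences of
degrees. Since $\infty\in N$, the leading coefficient of $\det g$ is constant on $H$. So
$\cL_n$ is the pull-back of $\cL$ along $g\mapsto\det g(0)$. Choose $c$ with
$b_c-a_c\ge\deg N$. Then $b_i-a_j\ge\deg N$ for $i\le c\le j$. Hence the image of the affine
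map $g\mapsto g(0)$ is stable under translation by the space $W$ of matrices supported in
the positions $i\le c\le j$. It suffices to show that $R\Gamma_c(g_0+W,\det^*\cL)=0$ for
every matrix $g_0$.

The upper left $c\times(c-1)$ block of $g_0$ is killed by a non-zero row vector $v$. Choose a
column vector $w$ of length $c$ with $vw=1$, and pad both with zeros. Left multiplication by
$1+(\lambda-1)wv$ is an action of $\mathbb G_m$ on $g_0+W$ which multiplies the determinant
by $\lambda$. So the locus $\det\ne0$ is $\mathbb G_m\times\{\det=1\}$. Finally
$R\Gamma_c(\mathbb G_m,\cL)=0$, because $\mu_m$ acts trivially on $h(\PP^1)$ and fixes $0$ and
$\infty$.
\proofend

For a scheme $B$ over $\Bun$, we let $Q\to B\times U^{(n)}$ be the base change of $\pi$, and
keep the letters $\pi$ and $\sigma$. The next proposition is a substitute for the existence
of ramified Hecke eigensheaves.

\begin{proposition}\label{eigen}
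Let $f:Z\to U$ be smooth and projective, and let $E$ be an irreducible summand of rank $r$ of
$R^wf_*\Ql$. There is a divisor $N$ such that for every $n\ge1$ the following data exist:

i) a connected $k$-variety $B$, smooth over $\Bun$, and a smooth closed subvariety $i:B_0\to B$;

ii) a projective morphism $\phi:W\to B_0$ such that $W$ and the reduced closed fibers are smooth,
and a non-zero lisse sheaf $L$ on $B_0$, a shift of which is a summand of $\phi_*\Ql$;

iii) an $l$-adic complex $\mathcal A$ on an open substack of $\Bun$ containing $\sigma(Q)$, such that
$i_*L\boxtimes E^{(n)}$ is a summand of $\pi_*\sigma^*\mathcal A$.
\end{proposition}

\proof
{\it Step 1: a model.} Spread $f$ out over a smooth connected variety $S$ over a finite field
containing $\mu_m$, with geometric generic point ${\rm Spec}\,k$, such that $U_S$ is the complement
of disjoint sections and contains $0$. We freely shrink $S$ and pass to finite extensions of its
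function field. Then $\pi_1(U_S)$ preserves the $E$-isotypic part $E\otimes W_0$ of $R^wf_*\Ql$,
and acts projectively on $W_0$. We can assume that the image in $PGL(W_0)$ is so small that it lifts
to $SL(W_0)$. Dividing by this lift extends $E$ to a lisse sheaf $E_S$ on $U_S$. It is irreducible,
hence pure \cite[VII.6, VII.7]{Lafforgue}. By generic base change, we can assume that all fibers
$E_s$ are geometrically irreducible and have the same Euler characteristic. Their Artin conductors
are bounded by the Grothendieck--Ogg--Shafarevich formula, and we choose $N$ larger than all of them.

\smallskip
{\it Step 2: an identity of Hecke operators.} Let $\kappa$ be a finite field and $s\in S(\kappa)$.
The spherical Hecke algebras at the points of $U_s$ act on functions on $\Bun(\kappa)$. For an
effective divisor $D$ on $U_s$, let $T_D$ be the operator which sums over the subsheaves
$\E'\subseteq\E$ with divisor $D$. By the Satake isomorphism, a Weil sheaf $E'$ of rank $r$ on $U_s$
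defines a character $\theta_{E'}$ of the Hecke algebra, normalized so that $\theta_{E'}(T_D)$ is the
trace of Frobenius on the stalk of $E'^{(\deg D)}$ at $D$.

Let $\mathcal W_j$ be Laumon's sheaf on $\mathfrak H^j$ attached to $E_S^\vee(1)$. It consists of the
$S_j$-invariants in the direct image of $E_S^\vee(1)^{\boxtimes j}$ from the stack of complete flags between
$\E'$ and $\E$. Its trace function is the kernel of a Hecke operator $P_j$, and
\begin{equation}\label{RS}
\textstyle\sum_j\theta_{E'}(P_j)\,T^j=L(U_s,E'\otimes E_s^\vee(1),T).
\end{equation}
This is a local computation at the points of $U_s$, see \cite[\S3]{Laumon} and
\cite[Appendix]{FGV}. We claim that there is a $j$, independent of $\kappa$ and $s$, such that for
$\deg D=n$,
\begin{equation}\label{hecke}
T_DP_j=\theta_{E_s}(T_D)\,P_{j+n},\qquad\theta_{E_s}(P_{j+n})\ne0,
\end{equation}
where the first equation is between operators on finitely supported functions.

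By the spectral decomposition of $L^2(\Bun(\kappa))$ \cite{MW}, it suffices to test the equation on the
eigencharacters of automorphic forms of level $N$. Applying \cite[VI.9]{Lafforgue} to the cuspidal support,
we see that each of them is a $\theta_{E'}$ with $E'$ semi-simple. Lemma \ref{acyclic} and the trace formula
show that $\sum_{\deg D=\nu}{\rm tr}(F_D,\cL_\nu)\,T_D=0$ for $\nu\ge r\deg N$. Hence
$L(U_s,E'\otimes\cL,T)$ is a polynomial of degree less than $r\deg N$. By Grothendieck--Ogg--Shafarevich this
bounds the Swan conductors of $E'$, and then the dimension of $H^1_c(\bar U_s,E'\otimes E_s^\vee)$. Let $j$
exceed this bound.

If $E'$ is not geometrically isomorphic to $E_s$, then \eqref{RS} is a polynomial of degree less than $j$, and
$\theta_{E'}$ kills both sides of the equation. Otherwise $E'=E_s\otimes\lambda^{\deg}$, and \eqref{RS} equals
$R(\lambda T)/(1-\lambda T)$ with $R(T)=\det(1-TF\mid H^1_c(\bar U_s,\End(E_s)(1)))$. So
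$\theta_{E'}(P_\nu)=R(1)\lambda^\nu$ for $\nu\ge j$, whereas $\theta_{E'}(T_D)=\lambda^n\theta_{E_s}(T_D)$.
Moreover $R(1)\ne0$, because this $H^1_c$ has weights $\le-1$. This proves \eqref{hecke}.

\smallskip
{\it Step 3: non-vanishing.} The correspondence of \cite[VI.9]{Lafforgue} preserves conductors. By the choice
of $N$ and \cite{JPSS}, there is a non-zero cusp form of level $N$ on which the transposed Hecke operators act through
$\theta_{E_s}$. It vanishes at $\bigoplus\cO(a_i)$ if two consecutive $a_i$ differ by at least $\deg N$, because
it then equals its constant term at that point. The group $GL_r(\cO_N)$ permutes these forms, and acts
transitively on the trivializations of a given bundle. Tensoring with the line bundle of the point $0$
multiplies them by a non-zero scalar. So there are finitely many sections $S\to\Bun_S$ such that, for every $s$, some such form is
non-zero at one of them. One of these sections, say $\E_0$, works for a Zariski dense set of points $s$.

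Let $\cF_\nu$ be the direct image with compact support of $\mathcal W_\nu$ along the map
$\sigma^{-1}(\E_0)\to\Bun_S$, $g\mapsto\E$. Its trace function is $P_\nu\delta_0$, where $\delta_0$ is a non-zero
function supported at $\E_0$. Pairing with the cusp form and using \eqref{hecke}, we find that the trace function
of $\cF_{j+n}$ is non-zero over a dense set of points $s$.

\smallskip
{\it Step 4: sheaves.} Write a quasi-compact open substack containing the points where $\cF_{j+n}\ne0$ as a
quotient $[B/GL_c]$ of a scheme. The class of $\cF_{j+n}|_B$ in the Grothendieck group is non-zero over every
dense open subset of $S$. After shrinking $S$ and $B$, it is supported on a smooth connected closed subscheme $B_0$
dominating $S$, and equals $\sum n_a[i_*L_a]$ with distinct irreducible lisse sheaves $L_a$ and $n_a\ne0$. By
\eqref{hecke} and Chebotarev's theorem,
$$[\pi_*\sigma^*\cF_j]=\textstyle\sum_an_a[i_*L_a\boxtimes_SE_S^{(n)}].$$
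The sheaves $L_a\boxtimes_SE_S^{(n)}$ are, up to a common shift, intermediate extensions from the locus of reduced
divisors. They are simple and distinct, because $E^{\boxtimes n}$ is geometrically irreducible. Hence one of them is a
constituent of $\pi_*\sigma^*\mathcal A$, for a simple perverse constituent $\mathcal A$ of the restriction of $\cF_j$
to a quasi-compact open substack containing $\sigma(Q)$. Since $\cF_j$ is mixed, $\mathcal A$ is pure, and so is
$\pi_*\sigma^*\mathcal A$. By the decomposition theorem \cite{BBD}, after shifting $\mathcal A$ the constituent becomes a
direct summand over $\bar\F_p$, hence over $k$.

Now work over $k$. Shrink $B$ so that it is connected and the reduced scheme $B_0$ is smooth and connected, and let $L$ be an
irreducible summand of $L_a$. It is a subquotient of a cohomology sheaf of $\cF_{j+n}|_{B_0}$. By construction, this complex
is a shifted summand of $h_!\Ql$ for a morphism $h$ of finite type. By \cite{dJ}, after shrinking $B$ again, $L$ is a
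subquotient of some $R^\nu\phi_*\Ql$, where $\phi$ is a smooth projective morphism to a smooth variety finite over $B_0$,
followed by the projection to $B_0$. The decomposition theorem gives ii).
\proofend

\begin{proposition}\label{theta}
Let $E$ be as in Proposition \ref{eigen}. For all large $n$ there are an exact functor $\Theta$ from $DM(U^{(n)})$ to
itself and a natural transformation $u:\id\to\Theta$, together with compatible $l$-adic versions, such that

a) $\Theta$ preserves weights $\le0$;

b) $R\Gamma_c(U^{(n)},\Theta K\otimes\cL_n)=0$ for every $K$;

c) $u:E^{(n)}\to\Theta E^{(n)}$ is split injective.
\end{proposition}

\proof
Let $n\ge r\deg N$, and take the data of Proposition \ref{eigen}. The fiber product $Q\times_{\Bun}Q$, formed with
$\sigma$, is a scheme with smooth projections $p_1,p_2$. Its diagonal $\Delta$ gives a transformation
$$\id=p_{1!}\Delta_!\Delta^!p_2^!\longrightarrow p_{1!}p_2^!.$$
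This is split injective on $\mathcal G=\sigma^*\mathcal A$: there is an isomorphism $p_2^!\mathcal G\cong p_1^!\mathcal G$
which is the identity on the diagonal, and we can compose with $p_{1!}p_1^!\mathcal G\to\mathcal G$. By naturality and
adjunction, the transformation
$$\id\to\pi_*\pi^*\to\Theta_0:=\pi_*p_{1!}p_2^!\pi^*$$
is split injective on every summand of $\pi_*\mathcal G$, in particular on $i_*L\boxtimes E^{(n)}$.

Put $\mathcal B=i_*\phi_*\Lambda$ and choose $x\in B_0(k)$. The stalk $\mathcal B_x$ is a Chow motive. Define
$$\Theta K=\mathcal B_x^\vee\otimes\Theta_0(\mathcal B\boxtimes K)|_{x\times U^{(n)}},$$
and let $u$ be adjoint to the restriction of $\mathcal B\boxtimes K\to\Theta_0(\mathcal B\boxtimes K)$. Then a) is clear,
and c) follows by evaluating on a non-zero vector of $L_x$. For b), let $Q_x$ be the fiber of $Q$ over $x$. By base change and
the projection formula it suffices to show that $p_{2!}p_1^*\cL_n=0$ for $p_2:Q_x\times_{\Bun}Q\to Q$. The geometric fibers of
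this map are the affine spaces of Lemma \ref{acyclic}.
\proofend

\section{Finite dimensionality}
In this section we assume (D). If $\iota$ is an involution, we write $\epsilon=(1-\iota)/2$.

\begin{proposition}\label{key}
Let $f:Z\to U$ be smooth and projective of relative dimension $d-1$, with an involution over $U$. Suppose that
$\epsilon h(Z_x)$ is $(d-1)$-finite, with cohomology only in degree $d-1$, for all geometric points $x$. Let $Z'$ be the
pull-back of $Z$ to the covering $\tau^m=t$ of $U-\{0\}$, and let $\epsilon'$ be the product of $\epsilon$ with the idempotent
of a non-trivial character of $\mu_m$. Then $e^d_n\epsilon'^{\otimes n}$ acts as zero on $R\Gamma_c(Z'^n)$ for large $n$.
\end{proposition}

\proof
Let $K_n$ be the summand defined by $e^d_n\epsilon^{\otimes n}$ in the direct image of $\Lambda$ under $Z^n\to U^{(n)}$. It has
weight $0$. By the Koszul sign rule its realization is $E^{(n)}[-n(d-1)]$, where $E=\epsilon R^{d-1}f_*\Ql$. The summand of
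$R\Gamma_c(Z'^n)$ in question is $R\Gamma_c(U^{(n)},K_n\otimes\cL_n)$ for the appropriate $\chi$.

Decompose $E=E_1\oplus\dots\oplus E_c$ into irreducible sheaves. Choose $n_0$ such that Proposition \ref{theta} gives a functor
$\Theta_a$ on $U^{(n_0)}$ for each $E_a$, and let $n>(c+1)n_0$. With the addition map
$\add:U^{(n_0)}\times U^{(n-n_0)}\to U^{(n)}$ we obtain
$$u:K_n\to\add_*(K_{n_0}\boxtimes K_{n-n_0})\to K':=\textstyle\bigoplus_a\add_*(\Theta_aK_{n_0}\boxtimes K_{n-n_0}).$$
The motive $K'$ has weights $\le0$, and $R\Gamma_c(K'\otimes\cL_n)=0$ by the K\"unneth formula. So it suffices to show that $u$ is
split injective.

The generic stalk of $E^{(n)}$ is $\bigotimes_{i=1}^nE_{t_i}$. For every $a$ and every set $J$ of $n_0$ indices, the projection to
$\bigotimes_{i\in J}E_{a,t_i}\otimes\bigotimes_{i\notin J}E_{t_i}$ factors through $u$, by Proposition \ref{theta} c). These
projections are jointly injective by the pigeonhole principle. Thus $u$ is injective on cohomology at the generic point $\eta$.

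Choose a triangle $K''\to K'_\eta\to K^0$ with $K^0$ a Chow motive and $K''$ of weights $\le-1$. It descends, together with $u_\eta$, to a
finitely generated field. Since $H^i(K'')$ has Frobenius weights less than $i$, and $H^i(K_{n,\eta})$ is pure of weight $i$, the map
$K_{n,\eta}\to K^0$ is still injective on cohomology. By Lemma \ref{Dk} it has a retraction modulo homological equivalence. By
\eqref{extend} we obtain $v:K'\to K_n$ such that the realization of $vu$ is the identity at $\eta$. It is then the identity
everywhere, because $E^{(n)}$ has no sections supported on a proper closed subset.

Every geometric stalk of $K_n$ is a summand of a sum of tensor products of motives $\epsilon h(Z_x)$, hence is finite dimensional.
So $vu-1$ is nilpotent on all stalks, and $vu$ is invertible.
\proofend

\begin{theorem}\label{affine}
Let $X$ be smooth, projective and connected of dimension $d\ge1$ over $k$, and let $V$ be the complement of an effective ample
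divisor $H$. For large $n$, the cycle $e^d_n$ vanishes in $CH_{nd}(V^n\times V^n)$.
\end{theorem}

\proof
We use induction on $d$, for all $k$ at once. The case $d=1$ holds because $h^1(X)$ is odd, and the projectors to $h^0$ and $h^2$
can be chosen with support in $H\times X$ and $X\times H$.

Let $d\ge2$. Suppose that $W$ is smooth, projective and connected of dimension $d-1$, with an involution which fixes an ample divisor
pointwise. Then $\epsilon h(W)$ is $(d-1)$-finite by induction, because cycles supported on the boundary are killed by composing
with $\epsilon^{\otimes n}$ on both sides. Its cohomology lies in degree $d-1$, by Artin vanishing and duality.

\smallskip
{\it Step 1: a covering of $X$.} Replacing $H$ by a multiple, we can assume that it is given by a linear form $h$, in an embedding for
which a general pencil is a Lefschetz pencil \cite[XVII]{SGA7}. Take linear forms $s_0,s_1,a$ and a quadratic form $b$. Let
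$\tilde X\subseteq X\times\PP^1$ be defined by $s_0=ts_1$, and let $Z\to\tilde X$ be the double covering $y^2+ay+b=0$, with the involution
$y\mapsto-y-a$. For a general quadruple $(s_0,s_1,a,b)$, the following holds:

\smallskip\noindent
$(*)$ $Z$ is smooth, and $a^2-4b$ does not vanish on any component of a fiber of $Z\to\PP^1$. These fibers have only finitely many singular
points in total, all ordinary quadratic, and none over $0$ or $\infty$.

\smallskip
Indeed, fix a general pencil. The condition on $a^2-4b$ is satisfied in general, and we can also assume that the covering is etale over the
critical points of the pencil. The total space of $\cO(1)$ over $\tilde X$ has dimension $d+1$. A point of it over a non-critical point is
a singular point of a fiber of $Z$ subject to $d+1$ independent affine conditions, on the value of $a$ and on the $1$-jet of $b$ along the
fiber. That the singularity is not ordinary is a further condition, since the $1$-jet of $a$ and the $2$-jet of $b$ are arbitrary. Away from
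the exceptional divisor of $\tilde X$, so is the condition that $Z$ is singular. The points over the exceptional divisor form a set of
dimension $d$ only. Counting dimensions gives $(*)$.

Let $Y$ be the pull-back of $Z$ along $\tau^m=t$. It is smooth and projective, and $\Z/2\times\mu_m$ acts on it. We claim that
$M=\epsilon'h(Y)$ is $d$-finite.

\smallskip
{\it Step 2: reduction to the singular fibers.} Let $U\subseteq\A^1$ be the set of points with smooth fiber. Proposition \ref{key}
applies to $Z|_U$, because the involution fixes the divisor $2y+a=0$, which is ample on the fibers. So the cycle
$e_n\epsilon'^{\otimes n}$ on $Y^n\times Y^n$ vanishes on $Z'^n\times Y^n$. Using the inverse character and transposing, we see that it also
vanishes on $Y^n\times Z'^n$.

For each reduced fiber of $Y\to\PP^1$ outside $Z'$, let $F$ be its blow-up at the singular points. This is smooth; let $\alpha_F:M\to h(F)$ be
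the pull-back. By the first vanishing and the localization sequence, $e_n$ on $M^{\otimes n}$ is a sum of morphisms which begin with some
$\alpha_F$ in one factor. Composing with $e_n$, we can take this to be the first factor. By Lemma \ref{formal} c), it suffices to show that
every $\alpha_F$ is $d$-finite. Over $0$ and $\infty$ we have $\alpha_F=0$, because $\mu_m$ acts trivially on these fibers.

\smallskip
{\it Step 3: the singular fibers.} The restriction $\alpha_\eta:M_\eta\to\epsilon h(Y_\eta)$ to the generic fiber is $d$-finite by the second
vanishing, and $(d-1)$-finite because its target is. Hence $\alpha_\eta^{\otimes j}=0$ for some $j$. Let $D\subseteq F$ be the exceptional divisor, a
disjoint union of smooth quadrics $D_c$ of dimension $d-2$. By specialization \cite[20.3]{Fulton}, the cycle $\alpha_F^{\otimes j}$ vanishes on
$Y^j\times(F-D)^j$. So it is a sum of morphisms which end, in one factor, with the Gysin map $\gamma:h(D)(-1)\to h(F)$. Since $h(D)$ is a Tate
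motive, Lemma \ref{formal} b) settles the case of even $d$.

Let $d$ be odd. Then $F$ is connected, and $\gamma$ is the sum of the maps $\LL^i\to h(F)$ given by the classes $D_c^i$ for $1\le i\le d-1$. We have
$\deg D_c^{d-1}=\pm2$. Consider the correspondence
$$\rho=\Delta_F-\sum_c\sum_{i=1}^{d-2}\frac{D_c^{d-1-i}\times D_c^i}{\deg D_c^{d-1}}.$$
It kills $D_c^i$ for $1\le i\le d-2$. Moreover $\epsilon\rho\alpha_F=\alpha_F$, because the cycles $D_c^{d-1-i}$ have positive dimension and are
contracted in $Y$. The morphism $\epsilon\rho\gamma$ is given by zero-cycles of degree zero. Hence it factors through twists of $h^1$ of a curve, and is odd.
Applying Lemma \ref{formal} b) to $\alpha_F^{\otimes j}=(\epsilon\rho)^{\otimes j}\alpha_F^{\otimes j}$ proves the claim.

\smallskip
{\it Step 4: degeneration of the covering.} Choose a line in the space of quadruples which passes through $(h,h,h,0)$ and whose geometric generic point
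satisfies $(*)$. Let $\cO$ be its local ring at $(h,h,h,0)$. The equations $y^2+ay+b=0$ and $\tau^m=s_0/s_1$ define a torsor $\mathcal Y$ under
$\Z/2\times\mu_m$ over the open subset $s_0s_1(a^2-4b)\ne0$ of $X_\cO$. Its special fiber is the trivial torsor over $V$. The cycle
$e_n\epsilon'^{\otimes n}$ on $\mathcal Y^n\times_\cO\mathcal Y^n$ is a combination of graphs of automorphisms. By the claim it vanishes on the generic
fiber, hence on the special fiber. Its restriction to the component $V^n\times V^n$, taken on the same sheet in all factors, is $(2m)^{-n}e_n$.
\proofend

\noindent{\it Proof of Theorem \ref{kimura}.}
Let $X/\F_q$ be smooth and projective of dimension $d$, and write $\varphi$ for the Frobenius endomorphism. We show that $\varphi$ is algebraic on $h(X)$,
and that each generalized eigenspace $h(X)_\beta$ becomes finite dimensional over a finite extension. This suffices. Indeed, $h(X)_\beta$ has cohomology
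in at most one degree, so that it is even or odd over the extension, and rational Chow groups inject under field extensions.

We use induction on $d$, and can assume that $X$ is geometrically connected with $d\ge2$. Let $i:H\to X$ be a smooth hypersurface section over a finite
extension. By Theorem \ref{affine}, the idempotent $e_n$ of $h(X)^{\otimes n}$ is a sum of morphisms which, in one factor, begin with $i^*:h(X)\to h(H)$ or end
with $i_*:h(H)(-1)\to h(X)$. Hence for endomorphisms $f_1,f_2$ of $h(X)$,
\begin{equation}\label{star}
i^*f_1=0\ \text{ and }\ f_2i_*=0\quad\Longrightarrow\quad f_2f_1\text{ is $d$-finite}.
\end{equation}
Since $h(H)$ is finite dimensional, there is a non-constant polynomial $P$ which kills the Frobenius on $h(H)$ and $h(H)(-1)$. If $H$ is defined over
$\F_{q^e}$, then $f=P(\varphi^e)^2$ is $d$-finite by \eqref{star}. The partial trace of $e_nf^{\otimes n}$ over $n-1$ factors is a polynomial in $f$ with leading
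term $\pm f^n/n$. So $\varphi$ is algebraic, and $h(X)=\bigoplus h(X)_\beta$.

Fix $\beta$. As in \cite{KM}, we use Deligne's theorem on the greatest common divisor \cite[4.5.1]{Deligne}. It implies that, for a given number $\alpha$, there
is a smooth hypersurface section $H$ over some $\F_{q^e}$ such that $\alpha^e$ is not an eigenvalue of Frobenius on the vanishing cohomology of $H$. At most one of
$\beta$ and $\beta/q$ has weight $d-1$, so that we can avoid both $\beta^e$ and $(\beta/q)^e$.

Work over $\F_{q^e}$, and take generalized eigenspaces for $\beta^e$. By the Lefschetz theorems, the vanishing cohomology is the kernel of $i_*$ and a complement to the
image of $i^*$. Thus on these eigenspaces $i^*$ is surjective and $i_*$ is injective in cohomology. By (D) and the finite dimensionality of $h(H)$, there are a section
$s$ of $i^*$ and a retraction $t$ of $i_*$ as maps of Chow motives. Put $f_1=1-si^*$ and $f_2=1-i_*t$ on $h(X)_{\beta^e}$. Then $f_2f_1$ is $d$-finite by \eqref{star},
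and $1-f_2f_1$ factors through $h(H)\oplus h(H)(-1)$. By Lemma \ref{formal} a), $h(X)_{\beta^e}$ is finite dimensional, and it contains the base change of $h(X)_\beta$.
\proofend

\section{Finite generation and values of zeta-functions}\label{arith}
The following argument is due to Kahn \cite{Kahn}.

\begin{proposition}\label{kahn}
Let $Y/\F_q$ be smooth, projective and connected, with finite dimensional motive. If $Y$ satisfies Tate's conjecture in codimension $n$, then it satisfies Beilinson's conjecture in
codimension $n$, and the groups $H^i_W(Y,\Z(n))$ are finitely generated.
\end{proposition}

\proof
The Frobenius acts as $q^n$ on the motivic cohomology $H^i(Y,\Q(n))$, so that only $h(Y)_{q^n}$ contributes. The cohomology of this motive has dimension
$\rho=\rk A^n_{num}(Y)$. Dual bases for the intersection pairing split off $\rho$ copies of $\LL^n$. The complement is finite dimensional and has no cohomology, hence is zero.
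So $H^i(Y,\Q(n))=0$ for $i\ne2n$, and $CH^n(Y)\otimes\Q=A^n_{num}(Y)\otimes\Q$.

By \cite{KM}, the cycle classes form a basis of the generalized $q^n$-eigenspace in $l$-adic cohomology for every $l\neq p$, and in crystalline cohomology. Since
$H^i_W(Y,\Q(n))=H^i(Y,\Q(n))\oplus e\cdot H^{i-1}(Y,\Q(n))$ by \cite{GW}, the map
$$R\Gamma_W(Y,\Z(n))\otimes\Z_l\to R\Gamma_{cont}(Y,\Z_l(n))$$
is a rational isomorphism for every prime $l$, including $p$. It is always an isomorphism modulo $l$, hence is an isomorphism. The same holds for $\dim Y-n$, by duality. These two
statements imply finite generation \cite[Thm. 1.2]{GW}.
\proofend

\noindent{\it Proof of Theorem \ref{main}.}
Assume that $\delta(Y)>0$ for all $Y$. A cycle over $\bar\F_p$ is defined over a finite extension of $\F_q$, and a variety over this extension can be viewed as a variety over $\F_q$. So
Theorem \ref{density} a) gives (D), and all motives $h(Y)$ are finite dimensional by Theorem \ref{kimura}.

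Tate's conjecture in codimension $n$ holds for all smooth projective $Y$ of dimension at most $d$: in case a) by Theorem \ref{density} b), and trivially if $n\ge d$. By Proposition
\ref{kahn} and \cite[Cor. 5.5]{G}, their arithmetic cohomology in weight $n$ is finitely generated. Under $R(d)$, this implies the three parts of Conjecture \ref{conj} in weight $n$
for all schemes of dimension at most $d$, by \cite[Prop. 6.1, Thms. 6.4, 7.1]{G}.

For a single smooth projective $X$ satisfying Tate's conjecture in codimension $n$, the same argument gives parts a) and b) of the conjecture, and part c) is \cite[Thm. 1.3]{GW}.
Conversely, finite generation implies Tate's conjecture in codimension $n$ by \cite[Thm. 1.2]{GW}.
\proofend

\rem
The constant $\frac12$ is the limit of the method of Section 2: a quotient $G/P$ of order two would give $\delta(Y)=\frac12$. To obtain Theorem \ref{main} a) from any positive
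density, one would have to show that $G/P$ is connected. We have not been able to prove this.

\end{document}
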